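\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Tagged Particle in Deterministic Fluids]{Invariance Principle for a
Tagged Particle in Deterministic Single-File Fluids with Bounded Velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a tagged particle in an infinite Hamiltonian single-file fluid at
equilibrium converges to a nondegenerate Brownian motion, provided velocities
are bounded, as they are for the relativistic kinetic energy. The result holds
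for a hard core with an arbitrary smooth finite-range pair potential, at every
temperature and pressure. It covers hard points with unequal masses and hard
spheres in a narrow pipe. No integrability or ergodicity of the dynamics is
assumed.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest tasks of statistical mechanics is to deduce Brownian motion
from deterministic laws. A particle is singled out in a fluid at equilibrium,
randomness enters only through the initial condition, and one asks whether the
rescaled trajectory converges to a Wiener process.

Harris \cite{h} and Spitzer \cite{sp} answered this question for identical hard
points on the line. There a collision merely exchanges two velocities, so that
the system is a relabeled ideal gas. When one particle has a different mass,
Sinai and Soloveichik \cite{ss} and Sz\'asz and T\'oth \cite{st} obtained
diffusive upper and lower bounds. Other derivations let the model vary with the
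scale. Holley \cite{ho} sends the mass of the tagged particle to infinity, and
Bodineau, Gallagher and Saint-Raymond \cite{bgs} treat hard spheres in a
low-density limit.

For a fixed interacting fluid of positive density, the known results depend on
exact solvability. Recently Aggarwal and Nicoletti \cite{an} proved the Brownian
limit for the Toda lattice, at not too large densities, through the scattering
of its quasi-particles. For nonintegrable systems, such as hard points with
alternating masses or the Lennard-Jones gas, normal diffusion is supported by
simulations and by hydrodynamic arguments \cite{rdns}. The usual obstacle to a
proof is that the conserved quantities of the infinite dynamics are not known
\cite{s}. Doyon \cite{d} showed how to work with the Hilbert space of all of
them. His results concern two-point functions, along generalized limits, and do
not give a central limit theorem.

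In this article we prove the invariance principle for a general class of fluids
in which particles cannot overtake each other. To our knowledge, it is the first
such result for an interacting fluid at fixed density which does not rely on
solvability. We also obtain the joint Gaussian limit of all trajectories, an
Einstein relation, and a central limit theorem for the current of hard spheres
in a pipe of any width.

We assume that the kinetic energy has a bounded gradient. Olla, Varadhan and Yau
\cite{ovy} make the same assumption in their derivation of the Euler equations,
but here no noise is added. Our proof does not cover the exactly quadratic
kinetic energy. The diffusion coefficient is given by a spectral formula and
shown to be positive, but we do not evaluate it.

Let us describe the method. Since order is preserved, the displacement of a
particle can be expressed through the field of gaps, a classical device for
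stochastic dynamics \cite{a,jl}. We decompose this field into martingale
differences, in the manner of Gordin \cite{g}, but in space instead of time. The
filtration is generated by everything that happens in a space-time wedge
$\{(i,t): i\le x-R|t|\}$, as for the wedge algebras of quantum field theory
\cite{b}. One unit of time shifts this filtration by at most $R$. In Fourier
variables the evolution is therefore a trigonometric polynomial with bounded
operator coefficients, however chaotic the motion may be, and its long-wave
limit follows from the mean ergodic theorem.

The proof has three steps. In Section \ref{sec3} we show that influence spreads
at a finite speed, so that a distant wedge says almost nothing about the origin.
In Section \ref{sec4} we approximate displacements by martingales. In Section
\ref{sec5} we prove tightness and conclude. The Gibbs state and the dynamics are
constructed in Section \ref{sec6}.

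\section{Notation and Results}
\label{sec2}

Fix $d\ge1$. The centers of the particles move in the tube $\bb R\times D$,
where $D$ is a closed ball of diameter $w>0$ in $\bb R^{d-1}$. If $d=1$ the tube
is the line. Particle $i$ has mass $m_i$, position $\mb x_i=(q_i,y_i)$ and
momentum $\mb p_i\in\bb R^d$. The Hamiltonian is
\[
H\;=\;\sum_i e_{m_i}(\mb p_i)\;+\;\sum_{i<j}\phi(|\mb x_i-\mb x_j|)\;,
\qquad e_m(\mb p)=\sqrt{m^2+|\mb p|^2}\;.
\]
All speeds are thus smaller than $1$. We write $p_i$ and $v_i$ for the first
components of the momentum and of the velocity.

Particles have a hard core of diameter $a>0$. The potential $\phi$ is of class
$C^2$ on $(a,\infty)$ and vanishes on $[b,\infty)$ for some $b>a$. At $a$, it
either has a $C^2$ extension or tends to $+\infty$. If $d=1$ and $\phi\ge0$ we
also allow $a=0$, the particles being impenetrable points. Collisions, between
two particles or with the wall, are elastic: the impulse is normal to the
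constraint and has the unique nonzero size which preserves the kinetic energy.

At each time, particles are labeled so that $q_i\le q_{i+1}$. We assume one of
the following.
\begin{itemize}
\item[(S)] \emph{Single file}: $d=1$ or $w<a$. The masses
$m=(m_i)_{i\in\bb Z}$ form a stationary ergodic sequence in a compact subset of
$(0,\infty)$.
\item[(E)] \emph{Equal masses}: $w$ is arbitrary and all the $m_i$ equal a
constant. Two particles exchange labels when one overtakes the other.
\end{itemize}

Let $r_i=q_i-q_{i-1}$ and $\omega_i=(r_i,y_i,\mb p_i)$. The \emph{internal
state} of the particles $j,\dots,k$ consists of $(r_i)_{j<i\le k}$ and
$(y_i,\mb p_i)_{j\le i\le k}$. Fix an inverse temperature $\beta>0$ and a
pressure $P>0$. Given the masses, let $\mu_{j,k}$ be the probability measure on
admissible internal states with density proportional to
\[
\exp\{-\beta H-\beta P(q_k-q_j)\}\;.
\]
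As $j\to-\infty$ and $k\to\infty$, it converges to a law $\bb P_m$ for
$\omega=(\omega_i)_{i\in\bb Z}$, the Gibbs state seen from particle $0$. The
infinite dynamics $\omega(t)=\Phi_t\omega$ is defined almost surely and
preserves $\bb P_m$. These facts are proved in Section \ref{sec6}. Denote by
$\bb P$ the joint law of $(m,\omega)$, by $\bb E_m$ and $\bb E$ the
expectations, and by $\|\cdot\|_\gamma$ the norm of $L^\gamma(\bb P)$.

Set $q_0(0)=0$, let $\ell=\bb E[r_0]$, and define $q_s(t)$ for real $s$ by
linear interpolation. The displacement field is
\[
Y^N(u,t)\;=\;\frac{q_{uN}(tN)-uN\ell}{\sqrt N}\;,\qquad u\in\bb R,\ t\ge0\;.
\]
We say that $Z^N$ converges to $Z$ \emph{given the masses} if
$\bb E_m[F(Z^N)]\to E[F(Z)]$ in probability for every bounded continuous $F$.
This implies convergence in law under $\bb P$. For a periodic sequence of
masses, made stationary by a uniform shift, it is convergence in law under each
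$\bb P_m$. Spaces of continuous functions carry the locally uniform topology.

\begin{theorem}
\label{t1}
There is a finite, compactly supported measure $\nu$ on $\bb R$, with
\begin{equation}
\label{eq:nu}
\frac1{\beta^2\,\bb E[p_0^2]}\;\le\;\int z^2\,\nu(dz)\;\le\;\bb E[v_0^2]\;,
\end{equation}
such that $Y^N$ converges in $C(\bb R\times\bb R_+)$, given the masses, to the
centered Gaussian field $Y$ with $Y(0,0)=0$ and
\begin{equation}
\label{eq:cov}
E\big[\{Y(u,t)-Y(u',t')\}^2\big]\;=\;\int|u-u'-z(t-t')|\,\nu(dz)\;.
\end{equation}
\end{theorem}

The limit is a L\'evy--Chentsov field, as for hard rods \cite{ffgs}, and $\nu$
describes the velocities of long density waves. Let
\[
\sigma^2\;=\;\int|z|\,\nu(dz)\;.
\]
By \eqref{eq:nu}, $0<\sigma<\infty$. Below, $B_t$ is a standard Brownian motion.
Under (S), $q_0(t)$ is the position of one and the same particle, and we obtain
our main result.

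\begin{theorem}
\label{t2}
Assume {\rm (S)}. Given the masses, $N^{-1/2}q_0(tN)$ converges in $C(\bb R_+)$
to $\sigma B_t$. Moreover, $t^{-1}\bb E[q_0(t)^2]\to\sigma^2$ as $t\to\infty$.
\end{theorem}

Let $J(t)=-\max\{i:q_i(t)\le0\}$ be the net number of particles which have
passed from $\{q\le0\}$ to $\{q>0\}$ by time $t$.

\begin{theorem}
\label{t3}
Assume {\rm (S)} or {\rm (E)}. For every $T>0$,
\[
\sup_{t\le T}N^{-1/2}\,\big|\ell J(tN)-q_0(tN)\big|\;\longrightarrow\;0
\]
in probability, and $N^{-1/2}J(tN)$ converges in law to $(\sigma/\ell)B_t$ in
the Skorohod topology.
\end{theorem}

Our last result concerns a weak departure from equilibrium. For $F\in\bb R$, a
positive integer $L$ and $N$ large, let $\bb P^{N,F}$ be the probability whose
density with respect to $\bb P$ is proportional to
\[
\exp\Big\{\frac{\beta F}{2\sqrt N}\,\big[q_{LN}(0)+q_{-LN}(0)\big]\Big\}\;.
\]
The initial pressure is raised by $F/(2\sqrt N)$ on the $LN$ gaps to the left of
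particle $0$, and lowered by the same amount on the $LN$ gaps to its right.

\begin{theorem}
\label{t4}
Assume {\rm (S)}, fix $T>0$, and let $L\ge T|z|$ for all $z$ in the support of
$\nu$. Under $\bb P^{N,F}$, the process $N^{-1/2}q_0(tN)$ converges in law in
$C([0,T])$ to $\sigma B_t+(\beta\sigma^2/2)Ft$.
\end{theorem}

The mobility is thus $\beta$ times the diffusion coefficient $\sigma^2/2$, which
is Einstein's relation.

\begin{remark}
The explicit form of $e_m$ plays no role. We use that it is even, strictly
convex and $C^2$, and that, uniformly in $m$, it has a bounded gradient and
grows linearly. It may for instance coincide with $|\mb p|^2/2m$ on an
arbitrarily large fixed ball.
\end{remark}

Throughout, $C$ and $c$ are positive constants which may change from line to
line.

\section{Finite Speed of Propagation}
\label{sec3}

Say that the gap $r_i$ is a \emph{cut} if $r_i>b$, and that it is \emph{wide} if
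$r_i>b+2$. There is no interaction across a cut, and a wide gap remains a cut
for one unit of time. Let $\mc F_n$ be the $\sigma$-algebra generated by the
whole sequence $m$ and by $\omega^n=(\omega_i)_{i\le n}$.

\begin{proposition}
\label{p:cone}
There are an integer $R\ge1$ and events $E_n\in\mc F_n$, $n\ge0$, such that
$\bb P_m[E_n^c]\le Ce^{-cn}$ for all $m$ and such that, on $E_n$, each variable
$\omega_i(t)$ with $t\in\bb Z$ and $i\le-R|t|$ coincides almost surely with an
$\mc F_n$-measurable variable.
\end{proposition}

\begin{proof}
Fix $m$. Let $\bb P^k$ be the law of $\omega^k$ given that $r_{k+1}$ is a cut.
Let $\Psi$ be the time-one evolution of the particles $i\le k$ when all the
others are removed. If $r_{k+1}(0)$ is wide, then
$\omega^k(1)=\Psi\omega^k(0)$. By Lemma \ref{l:gibbs}(b) and stationarity, for
every measurable set $\Gamma$,
\begin{align*}
\bb P_m[r_{k+1}>b+2]\;\bb P^k[\Psi^{-1}\Gamma]
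&\;=\;\bb P_m[r_{k+1}(0)>b+2,\ \omega^k(1)\in\Gamma]\\
&\;\le\;\bb P_m[r_{k+1}(1)>b,\ \omega^k(1)\in\Gamma]\\
&\;=\;\bb P_m[r_{k+1}>b]\;\bb P^k[\Gamma]\;.
\end{align*}
As the excess of a cut over $b$ is exponential with parameter $\beta P$,
\begin{equation}
\label{eq:dom}
\bb P^k[\Psi^{-1}\Gamma]\;\le\;e^{2\beta P}\,\bb P^k[\Gamma]\;.
\end{equation}

At each integer time we now retreat to the next wide gap on the left. Set
$k_{-1}=n$ and
\[
k_t\;=\;\max\{k<k_{t-1}:\ r_{k+1}(t)>b+2\}\;,\qquad t=0,1,\dots
\]
We have $\omega^{k_t}(t+1)=\Psi\omega^{k_t}(t)$, and this configuration
determines $k_{t+1}$. By induction, $k_t$ and $\omega^{k_t}(t)$ are
$\mc F_n$-measurable.

Let $g_0$ and $g$ be the laws of $\min\{j\ge1:r_{1-j}>b+2\}$ under $\bb P_m$ and
$\bb P^0$, respectively. By Lemma \ref{l:gibbs} they do not depend on $m$ and
have exponential tails. We claim that, for $n>j_0>\dots>j_t$,
\begin{multline*}
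\bb P_m\big[k_0=j_0,\dots,k_t=j_t,\ \omega^{j_t}(t)\in\Gamma\big]\\
\le\;e^{2\beta Pt}\,g_0(n-j_0)\prod_{s=1}^tg(j_{s-1}-j_s)\;
\bb P^{j_t}[\Gamma]\;.
\end{multline*}
For $t=0$ this is an equality, by Lemma \ref{l:gibbs}(b). To pass from $t$ to
$t+1$, let $\Gamma'$ be the set of configurations $\omega^{j_t}$ whose rightmost
wide gap is $r_{j_{t+1}+1}$ and for which $\omega^{j_{t+1}}\in\Gamma$. The same
lemma gives
$\bb P^{j_t}[\Gamma']=g(j_t-j_{t+1})\,\bb P^{j_{t+1}}[\Gamma]$. Applying the
induction hypothesis to $\Psi^{-1}\Gamma'$, and then \eqref{eq:dom}, proves the
claim.

Hence $\bb E_m[e^{\alpha(n-k_t)}]\le M^{t+1}$ for some $\alpha>0$ and
$M<\infty$. Choose $R$ with $Me^{-\alpha R}\le1/2$. Then
\[
\bb P_m[k_t<-Rt\text{ for some }t\ge0]
\;\le\;\sum_{t\ge0}M^{t+1}e^{-\alpha(n+Rt)}\;\le\;2Me^{-\alpha n}\;.
\]
The same argument applies to negative times. Take for $E_n$ the complement of
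the union of the two exceptional events.
\end{proof}

Define the \emph{wedge filtration} by
\[
\mc G_x\;=\;\sigma\big(m;\ \omega_i(t):t\in\bb Z,\ i\le x-R|t|\big)\;,
\qquad x\in\bb Z\;.
\]
Note that $\mc F_x\subset\mc G_x$. Let $\tau$ be the shift of the labels, acting
on functions so that $\tau m_i=m_{i+1}$ and $\tau\omega_i=\omega_{i+1}$, and let
$Uf=f\circ\Phi_1$. These are commuting unitary operators on $L^2(\bb P)$. From
the definition of the wedges,
\begin{equation}
\label{eq:wedge}
\tau L^2(\mc G_x)=L^2(\mc G_{x+1})\;,\qquad
U^{\pm1}L^2(\mc G_x)\subset L^2(\mc G_{x+R})\;.
\end{equation}

By Proposition \ref{p:cone}, a $\mc G_{-n}$-measurable function bounded by $1$
agrees, outside an event of probability $Ce^{-cn}$, with an
$\mc F_{-\lfloor n/2\rfloor}$-measurable function bounded by $1$. Combining this
with the mixing estimate of Lemma \ref{l:gibbs}(c), we obtain by duality
\begin{equation}
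\label{eq:mix}
\big\|\bb E[f|\mc G_{-n}]-\bb E[f|m]\big\|_1\;\le\;Ce^{-cn}\|f\|_\infty
\end{equation}
for every bounded function $f$ of $m$ and $(\omega_i)_{i\ge0}$. By translation
and density, $\bigcap_x\mc G_x=\sigma(m)$ up to null sets.

Call a real function $f$ \emph{regular} if it has moments of all orders, if
$\bb E[f|m]=0$, and if $\|f-f_n\|_1\le Ce^{-cn}$ for some functions $f_n$ of $m$
and $(\omega_i)_{|i|\le n}$. The functions $p_0$,
\[
\delta\;=\;r_1-\ell\qquad\text{and}\qquad
X\;=\;q_0(1)-q_0(0)\;=\;\int_0^1v_0(s)\,ds
\]
are regular. Indeed, $X$ is bounded, it is centered under $\bb P_m$ by
stationarity, and it is determined by the particles lying between the two wide
gaps which surround particle $0$.

\begin{lemma}
\label{l:reg}
If $f$ is regular and $1\le\gamma<\infty$, there are $C$ and $c$ such that
\[
\big\|\bb E[f|\mc G_{-n}]\big\|_\gamma+\big\|f-\bb E[f|\mc G_n]\big\|_\gamma
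\;\le\;Ce^{-cn}\;,\qquad n\ge0\;.
\]
\end{lemma}

\begin{proof}
By interpolation with a higher moment, it is enough to take $\gamma=1$. The
second term is at most $2\|f-f_n\|_1$. For the first, let $g$ be
$f_{\lfloor n/2\rfloor}$ truncated at $\pm M$, so that
$\|f-g\|_1\le C/M+Ce^{-cn}$. By a translate of \eqref{eq:mix},
\[
\big\|\bb E[f|\mc G_{-n}]\big\|_1\;\le\;2\|f-g\|_1+CMe^{-cn}\;.
\]
Now take $M=e^{cn/2}$.
\end{proof}

\section{Martingale Approximation of the Displacements}
\label{sec4}

For integers $x$ and $t\ge0$, let $h(x,t)=q_x(t)-q_0(0)-x\ell$. Then
$h(1,0)=\delta$, $h(0,1)=X$ and
\begin{gather}
\label{eq:coc}
h(x+x',t+t')\;=\;h(x,t)+\tau^xU^th(x',t')\;,\\
\label{eq:grad}
(\tau-1)\,h(x,t)\;=\;r_{x+1}(t)-r_1(0)\;=\;(\tau^xU^t-1)\,\delta\;.
\end{gather}
We shall solve \eqref{eq:grad} by a Fourier transform adapted to the wedges.

Consider the complex Hilbert spaces
\[
\mc H=\{f\in L^2(\bb P):\bb E[f|m]=0\}\;,\qquad
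\mc K=L^2(\mc G_0)\ominus L^2(\mc G_{-1})\;.
\]
The wedges generate the full $\sigma$-algebra and their intersection is
$\sigma(m)$. Therefore $\mc H=\bigoplus_x\tau^x\mc K$. For
$f=\sum_x\tau^xf^{(x)}$ with $f^{(x)}\in\mc K$, set
\[
\hat f(\theta)=\sum_xe^{\ii x\theta}f^{(x)}\;,\qquad\text{so that}\qquad
\|f\|_2^2=\frac1{2\pi}\int_{-\pi}^{\pi}\|\hat f(\theta)\|^2\,d\theta\;.
\]
The shift $\tau$ becomes multiplication by $e^{\ii\theta}$. By Lemma
\ref{l:reg}, $\hat f$ is smooth when $f$ is regular. Let
$S_n=\sum_{x=0}^{n-1}\tau^x$. By Fej\'er's theorem, if $f$, $g$ are real and
$\hat f$, $\hat g$ are continuous,
\begin{equation}
\label{eq:fejer}
\langle\hat f(0),\hat g(0)\rangle\;=\;
\lim_{n\to\infty}n^{-1}\,\bb E[S_nf\,S_ng]\;.
\end{equation}

Let $f\in\mc K$. By \eqref{eq:wedge}, $Uf$ belongs to $L^2(\mc G_R)$. It is also
orthogonal to $L^2(\mc G_{-R-1})$, because $U^{-1}$ maps this space into
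$L^2(\mc G_{-1})$. Thus $Uf=\sum_{|x|\le R}\tau^xW_xf$ for some contractions
$W_x$ of $\mc K$. Since $U$ commutes with $\tau$,
\[
\widehat{Uf}(\theta)=W(\theta)\hat f(\theta)\quad\text{for all }f\in\mc H\;,
\qquad\text{where}\quad W(\theta)=\sum_{|x|\le R}e^{\ii x\theta}W_x\;.
\]
Such representations are familiar for commuting isometries \cite{bcl}. The
identities $U^*U=UU^*=1$ say that the trigonometric polynomials
$W(\theta)^*W(\theta)$ and $W(\theta)W(\theta)^*$ are equal to $1$. Hence each
$W(\theta)$ is unitary and, in operator norm,
\begin{equation}
\label{eq:exp}
W(\theta)\;=\;W(0)(1-\ii\theta V)+O(\theta^2)\;,
\end{equation}
where $V=\ii W(0)^*W'(0)=-W(0)^*\sum_xxW_x$ is bounded and self-adjoint.

Let $\mc Q$ be the space of vectors fixed by $W(0)$, let $\Pi$ be the orthogonal
projection on $\mc Q$, and let $A$ be the restriction of $\Pi V$ to $\mc Q$.
Then $A$ is a bounded self-adjoint operator on $\mc Q$ which maps real functions
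to real functions. The space $\mc Q$ plays the part of the space of conserved
quantities in \cite{s,d}. We only need two of its elements.

\begin{lemma}
\label{l:cons}
The vectors $\mf r=\hat\delta(0)$ and $\mf p=\hat p_0(0)$ belong to $\mc Q$, and
\[
\frac1{\beta^2\,\bb E[p_0^2]}\;\le\;\|A\mf r\|^2\;\le\;\bb E[v_0^2]\;.
\]
\end{lemma}

\begin{proof}
The function $S_n(U-1)\delta=\tau^nX-X$ is bounded by $2$. By \eqref{eq:fejer},
$(W(0)-1)\mf r=0$. In the same way, $\mf p\in\mc Q$ will follow from
\begin{equation}
\label{eq:mom}
\sup_{n\ge1}\ \sup_{0\le s\le1}\
\Big\|\sum_{i=0}^{n-1}\{p_i(s)-p_i(0)\}\Big\|_2\;<\;\infty\;.
\end{equation}
Let $j$ be the largest label $i\le0$, and $k$ the smallest label $i\ge n$, for
which $r_i(0)$ is wide. The sum $\sum_{j\le i<k}p_i(s)$ is constant on $[0,1]$.
By H\"older's inequality and stationarity, the norm in \eqref{eq:mom} is at most
\[
2\,\|p_0\|_4\Big\{\sum_{i<0}\bb P[j\le i]^{1/4}
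+\sum_{i\ge n}\bb P[k>i]^{1/4}\Big\}\;,
\]
which is bounded by Lemma \ref{l:gibbs}(c). This proves \eqref{eq:mom}.

By \eqref{eq:grad},
$(e^{\ii\theta}-1)\hat X(\theta)=(W(\theta)-1)\hat\delta(\theta)$.
Differentiate at $\theta=0$ and apply $\Pi$. Since $\Pi W(0)=\Pi$, we get
\[
A\mf r\;=\;-\Pi\hat X(0)\;.
\]
Given the masses, the momenta at any fixed time are independent and symmetric.
Hence $\|S_nX\|_2\le\sqrt n\,\|v_0\|_2$, and the upper bound follows from
\eqref{eq:fejer}. On the other hand,
\[
-\langle\mf p,A\mf r\rangle\;=\;\langle\mf p,\hat X(0)\rangle
\;=\;\lim_{n\to\infty}\frac1n\int_0^1
\bb E\Big[\sum_{i=0}^{n-1}p_i(0)\sum_{i=0}^{n-1}v_i(s)\Big]\,ds\;.
\]
By \eqref{eq:mom}, replacing $p_i(0)$ with $p_i(s)$ changes the expectation by
$O(\sqrt n)$. The limit is therefore $\bb E[p_0v_0]$, which equals $1/\beta$ by
an integration by parts. Since $\|\mf p\|^2=\bb E[p_0^2]$, Schwarz's inequality
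gives the lower bound.
\end{proof}

Define $\nu$ as the spectral measure of $A$ associated with $\mf r$. It has
compact support, and Lemma \ref{l:cons} is \eqref{eq:nu}. Using the spectral
projections of $A$, set
\[
\psi_{u,t}(s)\;=\;\big(\mb 1\{s<u-tA\}-\mb 1\{s<0\}\big)\,\mf r\;,
\qquad s\in\bb R\;.
\]
This is a real element of $L^2(\bb R;\mc K)$, and the spectral theorem gives
\begin{equation}
\label{eq:psi}
\|\psi_{u,t}-\psi_{u',t'}\|^2_{L^2(\bb R;\mc K)}
\;=\;\int|u-u'-z(t-t')|\,\nu(dz)\;.
\end{equation}
By a \emph{step function} we mean a finite sum of real elements of $\mc K$
multiplied by indicators of bounded intervals. For a step function $\psi$, let
\[
M_N(\psi)\;=\;\frac1{\sqrt N}\sum_{x\in\bb Z}\tau^x\psi(x/N)\;.
\]
The summands are martingale differences for the filtration $(\mc G_x)$.

\begin{proposition}
\label{p:mart}
For every $u\in\bb R$, every $t\ge0$ and every step function $\psi$,
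\[
\lim_{N\to\infty}
\big\|N^{-1/2}h(\lfloor uN\rfloor,\lfloor tN\rfloor)-M_N(\psi)\big\|_2
\;=\;\|\psi_{u,t}-\psi\|_{L^2(\bb R;\mc K)}\;.
\]
\end{proposition}

\begin{proof}
The formula
$(I_Nf)(\xi)=N^{-1/2}\hat f(\xi/N)\,\mb 1\{|\xi|\le\pi N\}$ defines an isometry
from $\mc H$ into $L^2(\bb R,d\xi/2\pi;\mc K)$. Write
$\tilde\psi(\xi)=\int e^{\ii\xi s}\psi(s)\,ds$. For $|\xi|\le\pi N$,
\[
(I_NM_N(\psi))(\xi)\;=\;\frac1N\sum_xe^{\ii\xi x/N}\psi(x/N)\;.
\]
This converges to $\tilde\psi(\xi)$. Summing the geometric series, we see that
its norm is at most $C/(1+|\xi|)$. The convergence thus holds in $L^2$.

Let $x_N=\lfloor uN\rfloor$, $t_N=\lfloor tN\rfloor$ and
$h_N=N^{-1/2}h(x_N,t_N)$. By \eqref{eq:coc}, $h_N\in\mc H$. By \eqref{eq:grad},
for $0<|\xi|\le\pi N$,
\[
(I_Nh_N)(\xi)\;=\;
\frac{e^{\ii\xi x_N/N}\,W(\xi/N)^{t_N}-1}{N(e^{\ii\xi/N}-1)}\;
\hat\delta(\xi/N)\;.
\]
The norm of this vector is at most $C/|\xi|$. It is also at most
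$C(|x_N|+t_N)/N$, by \eqref{eq:coc} and because $\hat\delta$ and $\hat X$ are
bounded. Since $\hat\delta(\xi/N)\to\mf r\in\mc Q$, Lemma \ref{l:zeno} below
shows that
\[
\lim_{N\to\infty}(I_Nh_N)(\xi)\;=\;\frac{e^{\ii\xi(u-tA)}-1}{\ii\xi}\,\mf r
\;=\;\tilde\psi_{u,t}(\xi)\;.
\]
By dominated convergence, this limit also holds in $L^2$. Plancherel's identity
completes the proof.
\end{proof}

It remains to identify the limit of the powers of $W(\theta)$. The next lemma is
a form of the quantum Zeno limit under unitary kicks \cite{fp}. We prove the
version that we use.

\begin{lemma}
\label{l:zeno}
Let $\theta_N\to0$, and let $n_N\ge0$ be integers such that
$n_N\theta_N\to s\in\bb R$. Then $W(\theta_N)^{n_N}f\to e^{-\ii sA}f$ for every
$f\in\mc Q$.
\end{lemma}

\begin{proof}
The set $\mc C=\{e^{-\ii s'A}f:|s'|\le|s|+1\}$ is a compact subset of $\mc Q$.
By von Neumann's ergodic theorem,
\[
\varepsilon_k\;:=\;\sup_{g\in\mc C}
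\Big\|\frac1k\sum_{j=1}^kW(0)^jVg-Ag\Big\|\;\longrightarrow\;0
\quad\text{as }k\to\infty\;.
\]
Fix $k$ and let $g\in\mc C$. As $W(0)g=g$, \eqref{eq:exp} gives
\[
W(\theta)^kg\;=\;g-\ii\theta\sum_{j=1}^kW(0)^jVg+O_k(\theta^2)\;.
\]
Consequently,
\[
\big\|W(\theta)^kg-e^{-\ii k\theta A}g\big\|
\;\le\;k|\theta|\,\varepsilon_k+C_k\theta^2\;.
\]
For large $N$, apply this to $g=e^{-\ii jk\theta_NA}f$,
$0\le j<\lfloor n_N/k\rfloor$. Since $W(\theta_N)$ is unitary, the errors add up.
The last steps, fewer than $k$, contribute at most $C_k|\theta_N|$. We obtain
\[
\big\|W(\theta_N)^{n_N}f-e^{-\ii n_N\theta_NA}f\big\|
\;\le\;n_N|\theta_N|\,\varepsilon_k+C_k\big(n_N\theta_N^2+|\theta_N|\big)\;.
\]
Let $N\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Invariance Principle for the Tagged Particle}
\label{sec5}

We begin with the moment estimate needed for tightness.

\begin{lemma}
\label{l:six}
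For all integers $x$ and $t\ge0$, $\|h(x,t)\|_6\le C(|x|+t)^{1/2}$.
\end{lemma}

\begin{proof}
Let $T$ be either $\tau$ or $\tau^{R+1}U$, and define the $\sigma$-algebra
$\mc A_j$ by $L^2(\mc A_j)=T^jL^2(\mc G_0)$. By \eqref{eq:wedge},
$TL^2(\mc G_x)\supset L^2(\mc G_{x+1})$. Therefore $(\mc A_j)$ is increasing,
with $\mc A_j\supset\mc G_j$ and $\mc A_{-j}\subset\mc G_{-j}$ for $j\ge0$.

Let $f$ be regular and let $\Delta_j=\bb E[f|\mc A_j]-\bb E[f|\mc A_{j-1}]$. By
Lemma \ref{l:reg}, $f=\sum_j\Delta_j$ and $\sum_j\|\Delta_j\|_6<\infty$. For
each $j$, $(T^k\Delta_j)_k$ is a sequence of martingale differences. Burkholder's
and Minkowski's inequalities yield
\[
\Big\|\sum_{k=0}^{n-1}T^kf\Big\|_6\;\le\;C\sqrt n\,\sum_j\|\Delta_j\|_6\;.
\]
With $T=\tau$ and $f=\delta$, this gives $\|h(x,0)\|_6\le C|x|^{1/2}$. With
$T=\tau^{R+1}U$ and the regular function $f=h(R+1,1)$, it gives
$\|h((R+1)t,t)\|_6\le Ct^{1/2}$. We conclude by \eqref{eq:coc}, writing
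$(x,t)=((R+1)t,t)+(x-(R+1)t,0)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.}
For real labels and times,
\[
\|q_s(t)-q_{s'}(t')\|_6\;\le\;|t-t'|+\|r_0\|_6\,|s-s'|\;.
\]
Use this bound at microscopic distances below $1$, and to round to integers at
larger distances. With Lemma \ref{l:six} and stationarity, it gives
\begin{equation}
\label{eq:kolm}
\bb E\big[|Y^N(u,t)-Y^N(u',t')|^6\big]\;\le\;C\,(|u-u'|+|t-t'|)^3\;.
\end{equation}
As $Y^N(0,0)=0$, Kolmogorov's criterion shows that $(Y^N)$ is tight under
$\bb P$.

Let $\psi$ be a step function and let $\kappa\ge0$. The shift is ergodic by
Lemma \ref{l:gibbs}(a). By Birkhoff's theorem, almost surely,
\[
\frac1N\sum_x\tau^x\,
\bb E\big[\psi(x/N)^2\,\mb 1\{|\psi(x/N)|\ge\kappa\}\,\big|\,\mc G_{-1}\big]
\;\longrightarrow\;
\int\bb E\big[\psi(s)^2\,\mb 1\{|\psi(s)|\ge\kappa\}\big]\,ds\;.
\]
Since $\sigma(m)\subset\mc G_x$ for all $x$, the summands of $M_N(\psi)$ are
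martingale differences under $\bb P_m$ for almost every $m$. Taking $\kappa=0$,
we see that the sum of their conditional variances converges to the constant
$\|\psi\|^2_{L^2(\bb R;\mc K)}$. Letting $\kappa\to\infty$, we obtain the
conditional Lindeberg condition. These are the two hypotheses of the martingale
central limit theorem \cite[Corollary 3.1]{hh}. For almost every $m$, the law of
$M_N(\psi)$ under $\bb P_m$ thus converges to the centered Gaussian law with
this variance.

Consider now a finite real linear combination
$Z_N=\sum_j\lambda_jY^N(u_j,t_j)$, and let
$\psi_*=\sum_j\lambda_j\psi_{u_j,t_j}$. Step functions are dense among the real
elements of $L^2(\bb R;\mc K)$. By Proposition \ref{p:mart}, for each
$\varepsilon>0$ there is a step function $\psi$ with
$\|\psi-\psi_*\|\le\varepsilon$ and
$\limsup_N\|Z_N-M_N(\psi)\|_2\le\varepsilon$. It follows that
\[
\bb E_m\big[e^{\ii Z_N}\big]\;\longrightarrow\;e^{-\|\psi_*\|^2/2}
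\quad\text{in probability.}
\]
By \eqref{eq:psi}, the right hand side is the characteristic function of the
field \eqref{eq:cov}.

Finally, take two copies of $Y^N$ which have the same masses and are independent
given $m$. The pair is tight. By the last display, it converges in law to two
independent copies of $Y$. For $F$ bounded and continuous, the first two moments
of $\bb E_m[F(Y^N)]$ therefore converge to $E[F(Y)]$ and $E[F(Y)]^2$. This is
convergence given the masses. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{t2}.}
We have $N^{-1/2}q_0(tN)=Y^N(0,t)$. By \eqref{eq:cov}, $Y(0,\cdot)$ is a
centered Gaussian process, starting from $0$, whose increments have variance
$\sigma^2|t-t'|$. It has therefore the law of $\sigma B$. The second moments
converge because \eqref{eq:kolm} provides uniform integrability. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{t3}.}
We use the usual inversion between positions and currents, see \cite{a,jl}. By
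the definition of $J$, there is $u_N(t)$ such that $q_{u_N(t)N}(tN)=0$ and
$|u_N(t)N+J(tN)|\le1$. Hence
\[
\big|Y^N(u_N(t),t)-\ell N^{-1/2}J(tN)\big|\;\le\;\ell N^{-1/2}\;.
\]
Fix $\varepsilon>0$. Since $(Y^N)$ is tight, with probability tending to $1$ we
have $q_{-\varepsilon N}(tN)<0<q_{\varepsilon N}(tN)$ for all $t\le T$. On this
event $\sup_{t\le T}|u_N(t)|\le\varepsilon$, because $q_s$ is nondecreasing in
$s$. Using tightness again,
$\sup_{t\le T}|Y^N(u_N(t),t)-Y^N(0,t)|\to0$ in probability. This proves the
first assertion, and the second follows from Theorem \ref{t1}. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{t4}.}
The density of $\bb P^{N,F}$ is proportional to
\[
\exp\big\{(\beta F/2)\,[Y^N(L,0)+Y^N(-L,0)]\big\}\;.
\]
By Lemma \ref{l:gibbs}(d), these variables are bounded in $L^2$ for large $N$.
Under $\bb P^{N,F}$, the field $Y^N$ therefore converges to $Y$ tilted by the
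corresponding exponential. Such a tilt preserves the covariance of a Gaussian
field, and adds to each coordinate its covariance with the exponent. By
\eqref{eq:cov} and the choice of $L$, for $t\le T$,
\begin{align*}
&E\big[Y(0,t)\,\{Y(L,0)+Y(-L,0)\}\big]\\
&\qquad=\;\frac12\int\big\{2|z|t+2L-|L+zt|-|L-zt|\big\}\,\nu(dz)
\;=\;\sigma^2t\;.
\end{align*}
The mean of $Y(0,t)$ is thus shifted by $\beta F\sigma^2t/2$. \qed

\section{Appendix}
\label{sec6}

We collect here the facts on the Gibbs state and on the dynamics which were used
above. The arguments are standard. We give them because the usual references
deal with the quadratic kinetic energy.

\begin{lemma}
\label{l:gibbs}
The measures $\mu_{j,k}$ converge, in total variation on each finite set of
labels, to a law $\bb P_m$ with the following properties.
\begin{itemize}
\item[(a)] The law of $(r_i,y_i)_{i\in\bb Z}$ does not depend on $m$. The momenta
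are independent of it and of each other, with densities proportional to
$e^{-\beta e_{m_i}}$. The measure $\bb P$ is shift invariant and ergodic.
\item[(b)] Given that $r_k$ is a cut, $r_k-b$ is exponential with parameter
$\beta P$, and this variable, the family $(\omega_i)_{i<k}$ and the family of
all remaining variables are independent. Given that $r_j$ and $r_{k+1}$ are
cuts, the internal state of the particles $j,\dots,k$ has law $\mu_{j,k}$ and is
independent of all other variables.
\item[(c)] If $\Gamma$ depends on $(\omega_i)_{i\le0}$ and $\Gamma'$ on
$(\omega_i)_{i\ge n}$, then
\[
\big|\bb P_m[\Gamma\cap\Gamma']-\bb P_m[\Gamma]\,\bb P_m[\Gamma']\big|
\le Ce^{-cn}\;.
\]
The gaps have exponential tails. So has, for each $s\ge0$, the distance from $0$
to the nearest label, on either side, such that $r_i>b+s$.
\item[(d)] For every $s>0$,
$\limsup_n\bb E\big[\exp\{s\,n^{-1/2}|r_1+\dots+r_n-n\ell|\}\big]<\infty$.
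\end{itemize}
\end{lemma}

\begin{proof}
The momenta factor out, so we consider only positions. A \emph{cluster} of size
$n$ is an admissible sequence $(r_i,y_i)_{1\le i\le n}$ with $r_1>b$ and
$r_2,\dots,r_n\le b$. Give it the weight
$\exp\{-\beta\mc U-\beta P\sum_ir_i\}$, where $\mc U$ is its potential energy,
and let $z_n$ be the integral of this weight.

The interaction between the first $n$ and the last $n'$ particles of a cluster
of size $n+n'$ is bounded below by a constant. This is clear if $\phi\ge0$.
Otherwise $a>0$, and a piece of the tube of length $b$ contains a bounded number
of particles. Hence $z_{n+n'}\le Cz_nz_{n'}$. By Fekete's lemma,
$\zeta=\lim_nz_n^{1/n}$ is finite and $z_n\ge\zeta^n/C$. As $z_1>0$, the series
$\sum_nz_n\lambda^n$ increases from $0$ to $\infty$ on $[0,1/\zeta)$. Choose
$\lambda$ in this interval for which it equals $1$.

Multiplying the weights by $\lambda^n$ defines a probability on clusters. The
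size is aperiodic and has an exponential tail, and the total length has an
exponential tail as well. Define the law of $(r_i,y_i)_{i\in\bb Z}$ as the
stationary concatenation of independent clusters. Then (b) holds, because
distinct clusters do not interact and the factors $\lambda^n$ between two given
cuts have a constant product. The tail bounds in (c) are immediate.

By Kendall's theorem \cite[Theorem 15.1.1]{mt}, the renewal probabilities of an
aperiodic law with an exponential tail converge exponentially fast. Outside an
event of exponentially small probability, the first cut after $0$ has a label at
most $n/2$. Given this label, the law of the last cut in $(-\infty,n]$ is then
exponentially close, in total variation, to its stationary law. This proves the
mixing bound in (c). Together with (b), it gives the convergence of $\mu_{j,k}$.
It also gives the ergodicity in (a), since the product of a mixing system and an
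ergodic one is ergodic.

For (d), the length of a cluster minus $\ell$ times its size is centered and has
an exponential moment. The variable $|r_1+\dots+r_n-n\ell|$ is bounded by the
maximal modulus of the first $n$ partial sums of independent copies of it, plus
the contributions of two incomplete clusters, which have exponential tails.
Doob's and H\"older's inequalities give the bound.
\end{proof}

\begin{lemma}
\label{l:finite}
For finitely many particles, the motion is defined for all times for almost
every initial condition. It preserves Lebesgue measure, the energy and
$\sum_ip_i$.
\end{lemma}

\begin{proof}
We follow the usual argument for billiards \cite[Chapter 6]{cfs}. The boundary
of the configuration space lies in finitely many smooth hypersurfaces. Let
$\mb n$ be the unit normal at a point which belongs to only one of them, and let
$K$ be the total kinetic energy. On each line of direction $\mb n$ in momentum
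space, $K$ is strictly convex and tends to infinity at both ends. A collision
exchanges the two points of this line at which $K$ has a given value. Along the
line, $|\mb n\cdot\nabla K|\,ds=|dK|$. Collisions therefore preserve the flux
measure $|\mb n\cdot\nabla K|\,dS\,d\mb p$. By Liouville's theorem, the flow
preserves Lebesgue measure, and the collision map preserves the flux measure,
wherever they are defined. The conservation laws are clear.

Speeds are bounded and energy is conserved, so a trajectory can fail to be
continued in only two ways. It may reach the boundary tangentially or at the
intersection of two hypersurfaces. Such points have zero flux measure, so the
corresponding initial conditions form a null set. Or it may undergo infinitely
many collisions in finite time. Consider the boundary points whose forward
trajectory does so while its energy and positions stay bounded by $M$. They form
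a set of finite flux measure, which the collision map sends into itself. The
remaining lifetime strictly decreases under this map. By Poincar\'e's recurrence
theorem, the set is null for every $M$.
\end{proof}

The infinite dynamics is now defined by a cluster decomposition, as in
\cite{si}. For $|t|\le T$, split the configuration at all gaps larger than
$b+2T$ and let each finite block evolve by itself. These gaps remain cuts, so
the result solves the equations of motion and does not depend on $T$. By Lemmas
\ref{l:gibbs} and \ref{l:finite}, this defines $\Phi_t$ almost surely. It
commutes with the shift of the labels.

\begin{lemma}
For every $t$, the map $\Phi_t$ preserves $\bb P_m$.
\end{lemma}

\begin{proof}
Let $f$ be a bounded function of finitely many $\omega_i$. Denote by $\Psi_t$
the evolution of an isolated finite block. For the block $-n,\dots,n$, let
$\Lambda=q_n-q_{-n}$ and $Z=\exp\{-\beta P(\Lambda\circ\Psi_t-\Lambda)\}$, so
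that $Z\le e^{2\beta P|t|}$. By Lemma \ref{l:finite} and a change of variables,
\[
\int(f\circ\Psi_t)\,Z\,d\mu_{-n,n}=\int f\,d\mu_{-n,n}\;,\qquad
\int Z\,d\mu_{-n,n}=1\;.
\]

Let $r_j$ and $r_{k+1}$ be the first and the last gaps of the block which exceed
$b+2|t|$. With probability tending to $1$, $j<-n/2$ and $k>n/2$. On this event
$Z$ does not depend on the internal state of the particles $j,\dots,k$. Given
$j$, $k$ and all other variables, this state has law $\mu_{j,k}$, and it evolves
by itself up to time $t$.

As $j\to-\infty$ and $k\to\infty$, $\int f\circ\Psi_t\,d\mu_{j,k}$ converges to
$\bb E_m[f\circ\Phi_t]$. Indeed, $f\circ\Psi_t$ and $f\circ\Phi_t$ are the same
function of a finite window as soon as this window contains a gap larger than
$b+2|t|$ on each side of the labels on which $f$ depends. Letting $n\to\infty$
in the two identities above, we obtain $\bb E_m[f\circ\Phi_t]=\bb E_m[f]$.
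\end{proof}

\end{document}
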